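\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}

\title{Counting Zeros of Cosine Polynomials: Beyond the Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a sum of $N$ cosines with distinct non-negative integer frequencies changes sign at least $(\log N)^{2-o(1)}$ times in a period. The best previous lower bound for this problem of Littlewood, due to Bedert, was $(\log\log N)^{1-o(1)}$. For cosine polynomials $f$ with coefficients in an arbitrary fixed finite set of integers we obtain $(\log|f(0)|)^{1-o(1)}$ sign changes. The main new ingredient is a multi-scale form of Littlewood's $L_1$ inequality, which limits the number of scales that the spectrum of a non-negative exponential polynomial can occupy.
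\end{abstract}

\section{Introduction}

A \emph{cosine polynomial} is a finite sum $f(\theta)=\sum_{r\ge0}C_r\cos(r\theta)$ with real coefficients. In general such a function need not vanish anywhere, but arithmetic restrictions on the coefficients can force it to oscillate. The basic example is
\[ f_A(\theta)=\sum_{a\in A}\cos(a\theta), \]
where $A$ is a set of $N$ non-negative integers. Littlewood \cite[Problem 22]{Lit} asked for the least possible number $Z(N)$ of zeros of $f_A$ in a period, and suggested that it might be close to $N$.

Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} refuted this suggestion by proving $Z(N)=O(N^{5/6}\log N)$. Their bound was improved to $O((N\log N)^{2/3})$ by Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and by Konyagin \cite{Kon2}.

Lower bounds have come more slowly. After a partial result of Borwein and Erd\'elyi \cite{BE}, it was shown independently by Erd\'elyi \cite{Erd1} and Sahasrabudhe \cite{Sah} that $Z(N)\to\infty$, with the explicit bound $(\log\log\log N)^{1/2-o(1)}$ in \cite{Sah}. Erd\'elyi \cite{Erd2} raised the exponent to $1-o(1)$. Bedert \cite{Bed} then removed a logarithm, proving
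\[ Z(N)\ge c\,\frac{\log\log N}{\log\log\log N}. \]
To our knowledge this was the best bound available.

\subsection{Main results}

We improve Bedert's bound exponentially. Logarithms are to base $2$.

\begin{theorem}\label{thm:main}
If $A$ is a sufficiently large finite set of non-negative integers, then $f_A$ has at least
\[ \frac{(\log|A|)^2}{(\log\log|A|)^7} \]
sign changes, and hence at least this many distinct zeros, in $[0,2\pi]$.
\end{theorem}

The bounds of \cite{Sah,Erd2,Bed} extend to coefficients from any finite set of integers, with $|f(0)|$ in place of $N$. We obtain an exponential improvement in that setting as well.

\begin{theorem}\label{thm:general}
Let $S\subseteq\Z$ be finite, and let $f$ be a cosine polynomial with coefficients in $S$ for which $N=|f(0)|$ is sufficiently large in terms of $S$. Then $f$ has at least $\log N/(\log\log N)^5$ sign changes in $[0,2\pi]$. If $S$ has no negative element, then $f$ has at least $(\log N)^2/(\log\log N)^7$ sign changes.
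\end{theorem}

Unlike \cite{Erd2,Bed}, we do not track the dependence on $S$.

The earlier quantitative proofs rely on the solution of Littlewood's $L_1$ conjecture by Konyagin \cite{Kon1} and McGehee, Pigno and Smith \cite{MPS}, which controls the \emph{size} of a spectrum by an $L_1$ norm. We need to control its \emph{shape} too. Write $\T=\mathbb R/\Z$, $e(x)=e^{2\pi ix}$ and $\langle G,E\rangle=\int_\T G\overline E$. For an exponential polynomial $G(x)=\sum_{t\in\Z}\hat G(t)e(tx)$, let $\spec G=\{t:\hat G(t)\neq0\}$, and define the \emph{local norm}
\[ \Lambda_G(m,X)=\max\big\{|\langle G,\phi\rangle|:\ \|\phi\|_\infty\le1,\ \spec\phi\subseteq[m-X,m+X]\big\}. \]
It is non-decreasing in $X$ and lies between $|\hat G(m)|$ and $\|G\|_1$.

Given a set $B\subseteq\Z$ and parameters $P,R$, we call a \emph{scale} $j\ge1$
\begin{itemize}
\item \emph{occupied} if $B$ meets $[R^j,R^{j+1})$;
\item \emph{sparse} if, for every interval $I$ of length $R^{j+1}$, the set $B\cap I$ can be covered by $P^{17}$ intervals of length $R^j$.
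\end{itemize}

\begin{theorem}\label{thm:scales}
Let $H\ge2$, and let $P,W,J,R$ be positive integers, with $P$ larger than an absolute constant, such that
\[ P\ge\max\{11H,\ 4W+2,\ J\log R\}\qquad\text{and}\qquad R\ge P^{60}. \]
Let $G$ be an exponential polynomial with spectrum $B$. Suppose that $\|G\|_1\le H$ and that $\Lambda_G(m,W)\ge1$ for every $m\in B$. Then
\begin{enumerate}
\item $|B|\le P^{200H}$;
\item at most $40H$ scales $j\le J$ fail to be sparse;
\item if $G\ge0$, then only $O(H\log H)$ scales $j\le J$ are occupied.
\end{enumerate}
\end{theorem}

The example $G=2k+2\sum_{j\le k}\cos(2\pi R^jx)$ shows that the last bound is sharp up to the logarithm.

\subsection{A structure theorem for cosine polynomials with few sign changes}

Sahasrabudhe \cite{Sah} discovered that few zeros force the coefficient sequence to consist of a bounded number of periodic pieces. For $d$ zeros, Bedert \cite{Bed} bounds the number of pieces by $\exp\exp(O_S(d\log d))$ and their common period by $\exp(O(d\log\log d))$. We obtain the following.

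\begin{theorem}\label{thm:structure}
Let $S\subseteq\Z$ be finite and let $d\ge2$. Suppose that $f=\sum_rC_r\cos(r\theta)$ has coefficients in $S$ and at most $d$ sign changes in a period. Then the non-negative integers split into at most $K=\exp(O_S(\sqrt d\log^3d))$ intervals, on each of which $(C_r)$ is periodic with period at most $K$.
\end{theorem}

Theorem~\ref{thm:scales} also says where the breaks between pieces can be: they occupy only $d^{1/2+o(1)}$ scales. On the other hand, we shall see that a long piece with non-zero mean forces a break near almost every scale below its length. Theorems~\ref{thm:main} and~\ref{thm:general} come from comparing these two facts.

\subsection{Organization and notes}

Section~\ref{sec:prelim} collects facts about Fourier series and periodic sequences, and Section~\ref{sec:scales} proves Theorem~\ref{thm:scales}. In Section~\ref{sec:reduction} we attach to $f$ a non-negative polynomial whose spectrum marks the breaks in periodicity. Section~\ref{sec:structured} treats long pieces with non-zero mean, and Section~\ref{sec:proofs} assembles the proofs.

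The two-step plan of finding periodic structure and then exploiting it comes from \cite{Sah,Erd1}. So does the idea of multiplying $f$ by a polynomial that has the same sign and vanishes at roots of unity of small order. Our multiplier is a flattened version of the one in \cite{Sah}. Several other tools are adapted from known ones. Damping factors with one-sided spectrum are due to McGehee, Pigno and Smith \cite{MPS}. The test function in Claim~\ref{cl:descent} is of the kind used by Cohen \cite{Coh} and Davenport \cite{Dav}, and we use Riesz products as in the classical theory of lacunary series. Showing that integer Hankel determinants vanish because they are small is Pisot's method (see \cite{Sal}). The counting in Lemma~\ref{lem:period} is in the spirit of Nisan and Szegedy \cite{NS}.

\section{Preliminaries}\label{sec:prelim}

We write $\|x\|$ for the distance from $x$ to $\Z$, and $X\ll Y$ for $X=O(Y)$. For $X\in\N$, the Fej\'er kernel $K_X(x)=\sum_{|t|<X}(1-|t|/X)e(tx)$ satisfies $0\le K_X(x)\le K_X(0)=X$ and $K_X(x)\le1/(4X\|x\|^2)$. For Euler's function we use the standard bounds $\varphi(q)\ge\sqrt{q/2}$ and $\varphi(q)\gg q/\log\log(q+3)$.

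Our first lemma is a quantitative form of a theorem of Zygmund \cite[Ch.~VI, \S3]{Zyg}.

\begin{lemma}\label{lem:zyg}
Let $g:\T\to\mathbb C$ satisfy $|g|\le\alpha$, have total variation at most $V$, and have Lipschitz constant at most $\alpha Y$, where $Y\ge2$. Then, for $X\ge1$,
\[ \sum_t|\hat g(t)|\ll\alpha+\sqrt{\alpha V}\log Y\qquad\text{and}\qquad\sum_{|t|\ge X}|\hat g(t)|\ll\sqrt{\alpha VY/X}. \]
\end{lemma}
\begin{proof}
Put $g_X(x)=g(x+1/(4X))-g(x)$. By Parseval's formula,
\[ \sum_{X\le|t|<2X}|\hat g(t)|^2\le\|g_X\|_\infty\|g_X\|_1\ll\alpha\min(1,Y/X)\,V/X. \]
Apply Cauchy--Schwarz and sum over dyadic ranges.
\end{proof}

A periodic sequence $\lambda:\Z\to\mathbb C$ has a unique finite expansion
\[ \lambda(t)=\sum_{\xi\in\Q/\Z}\alpha_\xi e(-\xi t). \]
Its \emph{frequencies} are the $\xi$ with $\alpha_\xi\ne0$, and its \emph{mean} is $\alpha_0$. The \emph{order} of $\xi$ is its order in $\Q/\Z$. By Vandermonde's determinant, a sequence with at most $r$ frequencies that vanishes at $r$ consecutive integers is zero.

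For a fixed set of values, a linear recurrence forces periodicity already on a window of polynomial length.

\begin{lemma}\label{lem:rec}
Let $S\subseteq\Z$ be finite, and let $u,T\in\N$ with $T\ge u^{|S|}$. Suppose that $(x_t)$ takes values in $S$ and that $\sum_{j=0}^{u-1}c_jx_{i+j}=0$ for all $|i|\le2T$, where the $c_j$ are not all zero. Then $(x_t)$ agrees on $[-T,T]$ with an $S$-valued periodic sequence having fewer than $u$ frequencies.
\end{lemma}
\begin{proof}
Let $c_{j_0}$ and $c_{j_1}$ be the first and last non-zero coefficients. The solutions of the recurrence on all of $\Z$ form a space of dimension $j_1-j_0<u$. One of them, $\lambda$, agrees with $(x_t)$ on $[-2T+j_0,2T+j_1]\supseteq[-T,T]$.

Let $\mathcal V$ be spanned by the products of $|S|$ sequences, each of which is a solution or a constant. Then $\dim\mathcal V\le u^{|S|}$, and the shift acts invertibly on $\mathcal V$. By Cayley--Hamilton, a member of $\mathcal V$ that vanishes at $\dim\mathcal V$ consecutive integers vanishes everywhere. This applies to $\prod_{s\in S}(\lambda-s)$, so $\lambda$ is $S$-valued on $\Z$. Some string of $u$ consecutive values therefore repeats, and the recurrence makes $\lambda$ periodic. Each frequency $\xi$ gives a root $e(-\xi)$ of $\sum c_jz^j$.
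\end{proof}

\begin{lemma}\label{lem:norm}
Let $\lambda$ be a non-zero periodic integer sequence, and let $q$ be the largest order of a frequency. Then
\[ \prod_{\xi\text{ of order }q}|q\alpha_\xi|\ge1. \]
In particular, all $\varphi(q)$ elements of order $q$ are frequencies.
\end{lemma}
\begin{proof}
Fix a frequency $\xi$ of order $q$, and put $\omega=e(-\xi)$. Since $\alpha_\xi$ is the mean of $\lambda(t)e(\xi t)$, it lies in $\Q(\omega)$, and the product above is the modulus of the norm of $q\alpha_\xi$. So it is enough to show that $q\alpha_\xi$ is an algebraic integer.

Let $\eta$ run over the numbers $e(-\xi')$, where $\xi'$ is a frequency with $q\xi'\ne0$. The polynomial
\[ \sum_tE_tz^t=\frac{z^q-1}{z-\omega}\prod_\eta(z-\eta) \]
has algebraic integer coefficients, and $\sum_tE_t\lambda(t)=q\alpha_\xi\,\omega^{-1}\prod_\eta(\omega-\eta)$. Now $\omega-\eta$ is a unit unless $\eta/\omega$ has prime power order \cite[Proposition 2.8]{Was}. If that order were a power of $p$, the orders of $\eta$ and $\omega$ would have the same part prime to $p$. The order of $\eta$, being at most $q$, would then divide $q$, which it does not. So every $\omega-\eta$ is a unit.
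\end{proof}

The next lemma is not needed for Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:period}
Let $S\subseteq\Z$ be finite and let $Q\ge16$. If $\lambda$ is an $S$-valued periodic sequence whose frequencies have order at most $Q$, then its least period $\Pi$ satisfies $\log\Pi\ll_S\sqrt Q\log Q\log\log Q$.
\end{lemma}
\begin{proof}
Since $\Pi$ is the least common multiple of the orders, every prime power dividing it is at most $Q$. It therefore suffices to show that $O_S(\sqrt Q\log\log Q)$ primes $p>\sqrt Q$ divide $\Pi$. Below, $p$ ranges over these primes. Note that $p^2\nmid\Pi$.

Translation by $\Pi/p$ affects only the frequencies whose order is divisible by $p$, and no order is divisible by two of our primes. Hence, for any integers $k_p$,
\[ \lambda\Big(t+\sum_pk_p\Pi/p\Big)-\lambda(t)=\sum_p\big(\lambda(t+k_p\Pi/p)-\lambda(t)\big). \]
So the functions $\Delta_p(t)=\diam\{\lambda(t+k\Pi/p):k\in\Z\}$ satisfy $\sum_p\Delta_p(t)\le\diam S$ for all $t$.

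Fix $p$. As $\Pi$ is minimal, there is a $t_0$ for which $y(v)=\lambda(t_0+pv+\Pi/p)-\lambda(t_0+pv)$ is not the zero sequence. Its frequencies have order at most $Q/p<\sqrt Q$. By Parseval, Lemma~\ref{lem:norm} and the AM--GM inequality, the mean of $y^2$ is at least $\varphi(q)/q^2$ for some $q<\sqrt Q$. Also $y(v)^2\ll_S\Delta_p(t_0+pv)$. Since $\Delta_p$ has period $\Pi/p$, which is coprime to $p$, its mean on $t_0+p\Z$ equals its mean on $\Z$. That mean is thus $\gg_S1/(\sqrt Q\log\log Q)$, and summing over $p$ finishes the proof.
\end{proof}

\section{A Multi-scale Littlewood Inequality}\label{sec:scales}

In this section we prove Theorem~\ref{thm:scales}, and we assume its hypotheses throughout. Put $n=P^{17}$. For each $m\in B$ fix $\phi_m$ with
\[ \|\phi_m\|_\infty\le1,\qquad\spec\phi_m\subseteq[m-W,m+W],\qquad\langle G,\phi_m\rangle\ge1. \]
For non-empty $M\subseteq B$ put $\psi_M=|M|^{-1}\sum_{m\in M}\phi_m$, so that $\|\psi_M\|_\infty\le1$ and $\langle G,\psi_M\rangle\ge1$. Let $\theta_X(M)$ be the largest proportion of $M$ found among $X$ consecutive integers.

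We want to add many of the $\psi_M$ and keep the sum bounded. For this we build a factor $D_M$ that is tiny where $\psi_M$ is large, but that hardly changes correlations with $G$.

\begin{lemma}\label{lem:damp}
For each non-empty $M\subseteq B$ there is an exponential polynomial $D_M$ with
\begin{equation}\label{eq:damp}
\spec D_M\subseteq[-P^9(\diam M+2W),0],\qquad|D_M|\le\exp\Big(\frac1{2P}-P^3|\psi_M|^2\Big),
\end{equation}
and with the following property. Let $E=E_0(1-D_M)$, where $E_0$ is an exponential polynomial with $\|E_0\|_\infty\le2$. If $B\cap\spec E$ can be covered by $\nu$ intervals of length $X\in\N$, and
\begin{equation}\label{eq:cond}
\nu\,\theta_X(M)\le P^{-16},
\end{equation}
then $|\langle G,E\rangle|\le P^{-2}$.
\end{lemma}
\begin{proof}
Write $|\psi_M|^2=\sum c_te(tx)$ and $h=c_0+2\sum_{t<0}c_te(tx)$, so that $\re h=|\psi_M|^2$. By Cauchy--Schwarz, $\sum_t|\hat\phi_m(t)|\le\sqrt{2W+1}\le\sqrt{P/2}$. Hence $\sum_t|\hat h(t)|\le P$, and the sum of $|\hat h|$ over any $2X$ consecutive integers is at most $P\theta_{2X+2W}(M)\le P^2\theta_X(M)$. It follows that, for every $y$,
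\begin{equation}\label{eq:localL2}
\int K_X(y-x)|h(x)|^2\,dx\le\sum_{|t-t'|<X}|\hat h(t)\hat h(t')|\le P^3\theta_X(M).
\end{equation}
Set $D_M=(1-P^{-6}h)^{P^9}$. From $|1-P^{-6}h|^2\le1-2P^{-6}|\psi_M|^2+P^{-10}$ we obtain \eqref{eq:damp}, and also $|1-D_M|\le2P^3|h|$. Thus $|E|\le4P^3|h|$.

Let $\mathcal R$ be the set of integers $\rho$ such that $|\rho X-t|<X$ for some $t\in B\cap\spec E$. Then $|\mathcal R|\le3\nu$. Put $\sigma(x)=\sum_{\rho\in\mathcal R}e(\rho Xx)$. The Fourier coefficients of $\sigma K_X$ equal $1$ on $B\cap\spec E$, so $\langle G,E\rangle=\langle G,E*(\sigma K_X)\rangle$. Moreover $\int K_X|\sigma|^2=|\mathcal R|$. By Cauchy--Schwarz and \eqref{eq:localL2},
\[ |\langle G,E\rangle|\le H\|E*(\sigma K_X)\|_\infty\le H\sqrt{3\nu}\cdot4P^3\sqrt{P^3\theta_X(M)}\le P^{-2}.\qedhere \]
\end{proof}

Of any two test functions, only one has to be damped by the other. It will be important that this choice can be made pair by pair.

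\begin{lemma}\label{lem:glue}
Let $\cJ\subseteq\N$ have at most $P$ elements. For $j\in\cJ$ let $M_j\subseteq B$ be non-empty, and write $\psi_j=\psi_{M_j}$ and $D_j=D_{M_j}$. Let $\cN_j\subseteq\cJ\setminus\{j\}$ be sets such that $l\in\cN_j$ or $j\in\cN_l$ whenever $j\ne l$. Suppose that, for all $j\in\cJ$ and $l\in\cN_j$, the polynomial
\[ E_{j,l}=\psi_j(1-D_l)\prod_{k\in\cN_j,\ k<l}D_k \]
satisfies $|\langle G,E_{j,l}\rangle|\le P^{-2}$. Then $|\cJ|\le10H$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_j\psi_j\prod_{l\in\cN_j}D_l$. Its $j$th term equals $\psi_j-\sum_{l\in\cN_j}E_{j,l}$, so $\re\langle G,\Phi\rangle\ge|\cJ|/2$. It remains to show that $|\Phi|\le5$.

By \eqref{eq:damp}, any product of at most $P$ of the $D_l$ is bounded by $2$. Fix $x$, and call $j$ \emph{large} if $|\psi_j(x)|>1/P$. The indices that are not large contribute at most $2$ in total. At most one large $j$ has no large index in $\cN_j$, and it contributes at most $2$. By \eqref{eq:damp}, every other large index contributes at most $2e^{-P}$.
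\end{proof}

We apply Lemma~\ref{lem:glue} three times, verifying its hypothesis through \eqref{eq:cond}.

\begin{proof}[Proof of Theorem~\ref{thm:scales}(1)]
Suppose that $|B|>P^{200H}$. For $1\le j\le\lfloor10H\rfloor+1$, let $M_j$ consist of the $P^{18j}$ smallest elements of $B$, and let $\cN_j$ consist of the indices larger than $j$. The spectrum of $E_{j,l}$ lies in $(-\infty,\max M_j+W]$, so it contains at most $2P^{18j}$ elements of $B$. As $\theta_1(M_l)=P^{-18l}$, condition \eqref{eq:cond} holds with $X=1$. This contradicts Lemma~\ref{lem:glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scales}(2)]
For $m\in B$ let $\gap(m)$ be the distance to the previous element of $B$, with $\gap(\min B)=\infty$. Cut $B$ into \emph{$j$-blocks} by starting a new block at each $m$ with $\gap(m)\ge R^{j-1}$. Call $j$ \emph{fragmented} if some interval of length $R^{j+1}$ contains the first points of $n$ different $j$-blocks. Call $j$ \emph{solid} if it is not fragmented and some $j$-block has diameter at least $R^j$.

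If $j$ is not fragmented, then each interval of length $R^{j+1}$ meets at most $n$ of the $j$-blocks. So a scale that is neither fragmented nor solid is sparse.

\medskip\noindent\emph{Fragmented scales.} Let $\cJ$ be the set of fragmented $j\le J$ in one residue class modulo $3$. Let $M_j$ be a set of $n$ first points as in the definition, and let $\cN_j=\{l\in\cJ:l<j\}$. For $l\in\cN_j$, the polynomial $E_{j,l}$ is the average over $m\in M_j$ of
\begin{equation}\label{eq:single}
\phi_m(1-D_l)\prod_{k\in\cN_j,\ k<l}D_k.
\end{equation}
As $l\le j-3$, the spectrum of \eqref{eq:single} lies in $[m-W-P^{10}R^{j-2},\,m+W]$. Since $\gap(m)\ge R^{j-1}$, this interval meets $B$ only within $[m,m+W]$. So Lemma~\ref{lem:damp} applies to \eqref{eq:single}, with $X=1$, $\nu=P$ and $\theta_1(M_l)=P^{-17}$. Lemma~\ref{lem:glue} gives $|\cJ|\le10H$, and so at most $30H$ scales $j\le J$ are fragmented.

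\medskip\noindent\emph{Solid scales.} Now let $\cJ$ be the set of solid $j\le J$. For $j\in\cJ$ take the \emph{leftmost} $j$-block of diameter at least $R^j$. Let $x_j$ be its first point, and let $y_j$ be its least point with $y_j\ge x_j+R^j$. Then $y_j\le x_j+2R^j$. The gaps of the elements of $B\cap(x_j,y_j]$ sum to at least $R^j$. They are less than $R^{j-1}$, so they lie in at most $J\log R\le P$ dyadic ranges. Hence, for some $Y_j<R^{j-1}$, the set
\[ M_j=\{m\in B\cap(x_j,y_j]:\ Y_j\le\gap(m)<2Y_j\} \]
has at least $R^j/(2PY_j)$ elements. These are at least $Y_j$ apart, so
\begin{equation}\label{eq:theta}
\theta_1(M_j)\le2P/R,\qquad\text{and}\qquad\theta_X(M_j)\le4PX/R^j\ \text{ for }X\ge Y_j.
\end{equation}
For $j<l$ in $\cJ$, put $j$ in $\cN_l$ if $Y_l\ge P^{10}R^j$, and otherwise put $l$ in $\cN_j$. Note that a product of distinct $D_k$ with $k\le l$ has spectrum in $[-3P^9R^l,0]$. Let $l\in\cN_j$.

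If $l<j$, then $\gap(m)\ge P^{10}R^l$ for every $m\in M_j$. As before, the spectrum of \eqref{eq:single} meets $B$ only within $[m,m+W]$. By \eqref{eq:theta}, Lemma~\ref{lem:damp} applies to it with $X=1$ and $\nu=P$.

If $l>j$, take $X=P^{10}R^j>Y_l$. The spectrum of $E_{j,l}$ lies in the interval of length $P^{10}R^l$ with right endpoint $y_j+W$. This interval meets at most $nP^{10}R^{l-j-1}$ of the $j$-blocks. The blocks to the left of $x_j$ have diameter less than $X$, and so does $[x_j,y_j+W]$. We may thus take $\nu=2P^{27}R^{l-j-1}$, and \eqref{eq:theta} gives
\[ \nu\,\theta_X(M_l)\le2P^{27}R^{l-j-1}\cdot4P^{11}R^{j-l}=8P^{38}/R\le P^{-16}. \]

So Lemma~\ref{lem:glue} applies, and at most $10H$ scales $j\le J$ are solid.
\end{proof}

For the last part we build a Riesz product from one point of $B$ at each of many occupied scales. The points must be chosen so that the cross terms miss $B$.

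\begin{proof}[Proof of Theorem~\ref{thm:scales}(3)]
Let $\cJ$ be the set of occupied $j\in[2,J]$, in one residue class modulo $3$, for which $j-1$, $j$ and $j+1$ are all sparse. By part (2), it suffices to prove that $|\cJ|\ll H\log H$. Say that $m\in B$ \emph{clashes at} $j$ if some $m'\in B$ satisfies $R^j/4\le|m-m'|\le4R^{j+1}$.

\begin{claim}\label{cl:descent}
If $m\in B$ clashes at $j\in\cJ$, then there is an $m^*\in B$ with $|m^*-m|\le R^{j+2}$ and
\[ \Lambda_G(m^*,R^{j-1})\le\tfrac2{\sqrt5}\,\Lambda_G(m,R^{j+2}). \]
\end{claim}
\noindent\emph{Proof of claim.} Put $X=R^{j-1}$, $x_0=m$ and $x_1=m'$. For as long as possible, choose $x_{k+1}\in B$ within $3X$ of $2x_k-x_{k-1}$. For $k\le n^3$, the differences $x_k-x_{k-1}$ are within $3n^3X\le R^j/8$ of $m'-m$. So they have the same sign, and their moduli lie in $[R^j/8,5R^{j+1}]$. By sparseness at three consecutive scales, the part of $B$ in any interval of length $R^{j+2}$ is covered by $n^3$ intervals of length $X$. The process must therefore stop at some $x_k$ with $k<n^3$.

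Let $\phi$ and $\psi$ attain $\Lambda_G(x_k,X)$ and $\Lambda_G(x_{k-1},X)$ respectively, with $\langle G,\phi\rangle$ and $\langle G,\psi\rangle$ positive. The spectrum of $\phi^2\overline\psi$ lies within $3X$ of $2x_k-x_{k-1}$, so it misses $B$.

For complex $|z|,|z'|\le1$ we have $|4z+z'-z^2\overline{z'}|\le\sqrt{20}$. Indeed, after rotating both numbers we may assume that $z\in[0,1]$. The real part then has modulus at most $4z+1-z^2\le4$, and the imaginary part has modulus at most $2$.

The spectrum of $4\phi+\psi-\phi^2\overline\psi$ lies within $R^{j+2}$ of $m$. Testing $G$ against it gives
\[ \sqrt{20}\,\Lambda_G(m,R^{j+2})\ge4\Lambda_G(x_k,X)+\Lambda_G(x_{k-1},X). \]
So one of $x_k$ and $x_{k-1}$ serves as $m^*$. This proves the claim.

\medskip
Fix $i\in\cJ$ and start from a point of $B\cap[R^i,R^{i+1})$. Go through the $j\in\cJ$ with $j<i$ in decreasing order. Whenever the current point $m$ clashes at $j$, move to $m^*$. Call the final point $m_i$. Distinct elements of $\cJ$ differ by at least $3$, so the inequalities of Claim~\ref{cl:descent} can be chained. All the local norms involved lie in $[1,H]$, so there are $O(\log H)$ moves.

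The moves made at scales below any $j\in\cJ$ have total length at most $2R^{j-1}$. Hence $R^i/2\le m_i\le2R^{i+1}$. Moreover, if $j\in\cJ$, $j<i$, and no move was made at $j$, then
\begin{equation}\label{eq:noclash}
m_i+y\notin B\qquad\text{whenever}\quad R^j/3\le|y|\le3R^{j+1}.
\end{equation}
Join $i$ to each $j$ at which a move was made. In the resulting graph on $\cJ$, every vertex has $O(\log H)$ smaller neighbours. Greedy colouring gives an independent set $\mathcal I$ with $|\mathcal I|\gg|\cJ|/\log H$.

Expand the non-negative function $\prod_{i\in\mathcal I}(1-\re\phi_{m_i})$. Consider a term involving at least two indices, and let $i>j$ be the largest two. Every element of its spectrum has the form $\pm(m_i+y)$, where $|y|$ is within $3R^{j-2}+JW\le R^j/6$ of $m_j$. Since $G$ is real, $B=-B$, so by \eqref{eq:noclash} the term is orthogonal to $G$. Therefore
\[ 0\le\int G\prod_{i\in\mathcal I}(1-\re\phi_{m_i})=\int G-\sum_{i\in\mathcal I}\langle G,\phi_{m_i}\rangle\le H-|\mathcal I|, \]
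and so $|\cJ|\ll H\log H$.
\end{proof}

\section{Reduction to the Structured Case}\label{sec:reduction}

From now on $S\subseteq\Z$ is a finite set containing $0$, implied constants may depend on $S$, and $d$ is an integer that is sufficiently large in terms of $S$. We fix a non-zero exponential polynomial
\[ F(x)=\sum_ta_te(tx),\qquad a_t=a_{-t}\in S, \]
whose set $\cZ\subseteq\T$ of sign changes has at most $d$ elements. Put $Q=\lceil d\log^2d\rceil$, and let $U$ be the set of elements of $\Q/\Z$ of order at most $Q$, so that $|U|\le Q^2$. A \emph{pattern} is an $S$-valued periodic sequence whose frequencies all lie in $U$.

\begin{lemma}\label{lem:reduction}
There are a positive integer $W\le d^{O(1)}$ and an exponential polynomial $G\ge0$, with spectrum $B$, such that
\begin{enumerate}
\item $\|G\|_1\ll\sqrt d\log d\log\log d$;
\item $\Lambda_G(m,W)\ge1$ for every $m\in B$;
\item on any interval of integers at distance more than $W$ from $B$, the sequence $(a_t)$ agrees with a pattern.
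\end{enumerate}
\end{lemma}
\begin{proof}
We use the parameters
\[ r=d^3,\qquad u=d^4,\qquad T=u^{|S|+1},\qquad k=T^{20},\qquad L=2kr,\qquad W=4L. \]
Since $|S|\ge2$, we have $T\ge u^3$. Let
\[ p(y)=\int_0^y(1-v^2)^k\,dv\Big/\int_0^1(1-v^2)^k\,dv. \]
This is an odd polynomial of degree $2k+1$ that increases from $-1$ to $1$ on $[-1,1]$. The inequality $1-(y+v)^2\le(1-y^2)(1-v^2)$, valid for $y,v\ge0$, gives $1-p(y)\le(1-y^2)^k$ on $[0,1]$. For $\zeta\in[0,1)$ put $p_\zeta(x)=p(\sin\pi(x-\zeta))$. This function changes sign exactly on $\zeta+\Z$, has variation $2$ on $[0,1]$, and satisfies
\begin{equation}\label{eq:flat}
0\le1-|p_\zeta(x)|\le\exp(-k\|x-\zeta\|^2).
\end{equation}
As $|\cZ|$ is even, the functions
\[ w_0=\pm\prod_{\zeta\in\cZ}p_\zeta\qquad\text{and}\qquad w=w_0\prod_{\zeta\in U}p_\zeta^2 \]
are real exponential polynomials on $\T$. We choose the sign so that $w_0F\ge0$. Counted with multiplicity, $w$ has at most $r$ factors $p_\zeta$, so both spectra lie in $[-L,L]$.

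The variation of $w_0$ is at most $2d$, and its Lipschitz constant is $O(L)$ by Bernstein's inequality. So Lemma~\ref{lem:zyg} gives
\[ \|wF\|_1\le\int w_0F\ll\sum_t|\hat w_0(t)|\ll\sqrt d\log d. \]
We set $G=wF/\gamma$, where $\gamma=c/\log\log d$ and $c>0$ is a small constant. Then (1) holds. To prove (2) and (3), we show that a small local norm forces periodicity.

\begin{claim}\label{cl:hankel}
If $\Lambda_{wF}(m,2L)\le1/8$, then $(a_t)$ agrees on $[m-T,m+T]$ with an $S$-valued periodic sequence having fewer than $u$ frequencies.
\end{claim}
\noindent\emph{Proof of claim.} List the factors of $w$, with multiplicity, as $p_{\zeta_1},p_{\zeta_2},\dots$. Then
\[ 1-w^2=\sum_lg_l,\qquad\text{where}\quad g_l=(1-p_{\zeta_l}^2)\prod_{l'<l}p_{\zeta_{l'}}^2. \]
Let $|t|\le3T$. The exponential polynomial $g_l(x)\big(e(-tx)-e(-t\zeta_l)\big)$ has degree $O(L)$ and variation $O(T)$, and by \eqref{eq:flat} it is $O(T/\sqrt k)$ everywhere. By Bernstein's inequality and Lemma~\ref{lem:zyg}, the moduli of its coefficients sum to $O(Tk^{-1/4}\log L)=O(T^{-3})$. Integrating it against $F(x)e(-mx)$ and summing over $l$, we find that
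\begin{equation}\label{eq:decomp}
a_{m+t}=\widehat{w^2F}(m+t)+\sum_l\widehat{g_lF}(m)\,e(-t\zeta_l)+O(T^{-2}).
\end{equation}

Consider the matrix $(a_{m+i+j})$ with rows $|i|\le2T$ and columns $0\le j<u$. Let $\mathbf A$ be any $u\times u$ submatrix, and write $\mathbf A=\mathbf A_1+\mathbf A_2+\mathbf A_3$ according to \eqref{eq:decomp}. Then $\mathbf A_2$ has rank at most $r$, and the trace norm (the sum of the singular values) of $\mathbf A_3$ is $O(u^2T^{-2})\le1$. The trace norm of $\mathbf A_1$ is the maximum, over unitary matrices $(V_{ij})$, of
\[ \Big|\sum_{i,j}\overline{V_{ij}}\,\widehat{w^2F}(m+i+j)\Big|=\Big|\Big\langle wF,\ w\sum_{i,j}V_{ij}\,e((m+i+j)x)\Big\rangle\Big|. \]
The test function on the right is bounded by $u$, and its spectrum lies within $2L$ of $m$. So this trace norm is at most $u/8$.

Let $\sigma_1\ge\dots\ge\sigma_u$ denote singular values. We have $\sigma_1(\mathbf A)\ll u$, and $\sigma_{r+i}(\mathbf A)\le\sigma_i(\mathbf A_1+\mathbf A_3)$ by the min-max principle. Thus $\sum_{i>r}\sigma_i(\mathbf A)\le u/4$, and the AM--GM inequality gives
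\[ |\det\mathbf A|\le O(u)^r\,2^{-(u-r)}<1. \]
Being an integer, $\det\mathbf A$ is zero. So the $u$ columns of our matrix are dependent, and Lemma~\ref{lem:rec} proves the claim.

\begin{claim}\label{cl:pattern}
If $\Lambda_{wF}(m,W)<\gamma$, then $(a_t)$ agrees with a pattern on $[m-2L,m+2L]$, and $\widehat{wF}(m)=0$.
\end{claim}
\noindent\emph{Proof of claim.} Apply Claim~\ref{cl:hankel} at every integer of $[m-2L,m+2L]$. The sequences obtained at neighbouring integers agree at $2T\ge2u$ consecutive places, so they are equal. Thus $(a_t)$ agrees on $[m-2L,m+2L]$ with a single $S$-valued sequence $\lambda(t)=\sum\alpha_\xi e(-\xi t)$ having fewer than $u$ frequencies. It follows that
\begin{equation}\label{eq:local}
\widehat{wF}(t)=\sum_\xi\alpha_\xi w(\xi)e(-\xi t)\qquad\text{for }|t-m|\le L.
\end{equation}
Since $w$ vanishes on $U$, we are done if $\lambda$ is a pattern. Suppose instead that the largest order $q$ of a frequency exceeds $Q$. By Lemma~\ref{lem:norm} we have $\varphi(q)<u$, so $q\le2u^2\le T$. In particular, distinct frequencies are at least $T^{-2}$ apart.

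For each frequency $\xi$ choose a unimodular $\epsilon_\xi$ with $\alpha_\xi w(\xi)\overline{\epsilon_\xi e(m\xi)}\ge0$, and set
\[ \phi(x)=e(mx)\sum_\xi\epsilon_\xi K_L(x-\xi)/L. \]
By the decay of $K_L$, we have $\|\phi\|_\infty\le2$ and $|\phi(\xi)-\epsilon_\xi e(m\xi)|\le1/2$ at each frequency. By \eqref{eq:local}, $\langle wF,\phi\rangle=\sum_\xi\alpha_\xi w(\xi)\overline{\phi(\xi)}$. Hence
\begin{equation}\label{eq:smallmass}
\sum_\xi|\alpha_\xi w(\xi)|\le4\gamma.
\end{equation}

There are $\varphi(q)\gg d\log^2d/\log\log d$ elements of order $q$. All are at distance at least $T^{-2}$ from $U$, and at most $d$ are within $T^{-2}$ of $\cZ$. Discard $d$ of them, including all those close to $\cZ$. At the others, $|w(\xi)|\ge1/2$ by \eqref{eq:flat}. Since $|\alpha_\xi|\ll1$ and $q\le d^{O(1)}$, Lemma~\ref{lem:norm} shows that the product of the remaining numbers $|q\alpha_\xi|$ is at least $2^{-O(d\log d)}$. Their geometric mean is therefore at least $1/2$, and
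\[ \sum_\xi|\alpha_\xi w(\xi)|\ge\frac{\varphi(q)-d}{4q}\gg\frac1{\log\log d}. \]
For small enough $c$ this contradicts \eqref{eq:smallmass}, which proves the claim.

\medskip
Conclusion (2) is immediate from Claim~\ref{cl:pattern}. For (3), note that $\Lambda_{wF}(m,W)=0$ at every $m$ in the interval. The patterns obtained at neighbouring $m$ agree at more than $|U|$ consecutive places, so they coincide.
\end{proof}

\section{The Structured Case}\label{sec:structured}

Fix $G$, $B$ and $W$ as in Lemma~\ref{lem:reduction}. Put $P=\max\{4W+2,d^4\}$ and $n=P^{17}$. A \emph{stretch} is a maximal interval of integers at distance more than $W$ from $B$. On each stretch $(a_t)$ agrees with a pattern, which is unique if the stretch has at least $|U|$ elements. On the two infinite stretches this pattern is zero. Summing geometric series, we see that a pattern $\lambda$ with mean $\alpha_0$ satisfies
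\begin{equation}\label{eq:partial}
\Big|\sum_{t\in I}(\lambda(t)-\alpha_0)e(tx)\Big|\le O(Q^3)\le P
\end{equation}
for every finite interval $I$ and every $x$ with $\|x\|\le1/(2Q)$.

Let $\eps\in(0,1]$ be such that every pattern with $\alpha_0\neq0$ has $|\alpha_0|\ge\eps$, and put $R=\lceil(P/\eps)^{100}\rceil$. Sparse and occupied scales are defined using these $B$, $P$ and $R$.

\begin{lemma}\label{lem:structured}
Let $4\le j\le P/\log R$, and suppose that the scales $j$ and $j+1$ are sparse. If some stretch with at least $R^j$ elements carries a pattern of non-zero mean, then one of the scales $j-3,\dots,j+3$ is occupied.
\end{lemma}
\begin{proof}
Suppose that none of these scales is occupied. We find a sharp jump in the local average of $(a_t)$, and then show that $F$ is too small near $\|x\|\approx R^{-j}$ to produce it.

Let $b$ be the last element of the rightmost stretch that has at least $R^j$ elements and non-zero mean. Put $I_1=(b-R^j,b]$ and $I_2=(b,b+R^{j+1}]$. Let $c_t$ be the average of the coefficients of $F$ over $I_1+t$, minus their average over $I_2+t$.

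By \eqref{eq:partial}, the average over $I_1$ has modulus at least $\eps-P/R^j$. Since $j$ is sparse, the points of $I_2$ within $W$ of $B$ are covered by $2n$ intervals of length $2R^j$. The rest of $I_2$ consists of at most $2n+1$ intervals, each inside a stretch to the right of $b$. Each of these has fewer than $R^j$ elements or carries a pattern of mean zero. So the average over $I_2$ is $O(n/R)$, and
\begin{equation}\label{eq:jump}
|c_0|\ge\eps/2.
\end{equation}

Put $F_b(x)=F(x)e(-bx)$ and
\[ \phi(x)=R^{-j}\sum_{-R^j<t\le0}e(tx)-R^{-j-1}\sum_{0<t\le R^{j+1}}e(tx), \]
so that $c_t=\langle F_b,e(tx)\phi\rangle$. Using $\phi(0)=0$ and partial summation, we get
\begin{equation}\label{eq:phi}
|\phi(x)|\ll\min\Big\{1,\ R^{j+1}\|x\|,\ \frac1{R^j\|x\|}\Big\},\qquad|\phi'(x)|\ll\min\Big\{R^{j+1},\ \frac1{\|x\|}\Big\}.
\end{equation}
In particular, $\phi$ has variation $O(j\log R)=O(P)$.

Let $\chi$ be the continuous function of $\|x\|$ that equals $1$ on $[R^{-j-2},R^{1-j}]$, vanishes outside $[R^{-j-2}/2,\,2R^{1-j}]$, and is linear in between. Let $\beta(x)=\max\{0,1-R^{j+2}\operatorname{dist}(x,\cZ)\}$, with $\beta=0$ if $\cZ$ is empty. Both functions have variation $O(d)$ and Lipschitz constant $O(R^{j+2})$. We split
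\[ c_0=\langle F_b,\beta\phi\rangle+\langle F_b,(1-\beta)(1-\chi)\phi\rangle+\langle F_b,(1-\beta)\chi\phi\rangle. \]

\emph{The first term} equals $\sum_t\overline{\hat\beta(t)}c_t$. We have $c_t\ll1$ for all $t$, so by Lemma~\ref{lem:zyg} the range $|t|\ge R^{j+5/2}$ contributes $O(\sqrt d\,R^{-1/4})$. In the remaining range we use $|\hat\beta(t)|\le dR^{-j-2}$. By \eqref{eq:partial}, $|c_t|\le2P/R^j$ unless $b+t$ is within $2R^{j+1}$ of $B$. As $j+1$ is sparse, there are $O(nR^{j+3/2})$ such exceptional $t$ in this range. The first term is therefore $O(\sqrt d\,R^{-1/4}+dnR^{-1/2})$.

\emph{The second term.} By \eqref{eq:phi}, the function $(1-\beta)(1-\chi)\phi$ is $O(1/R)$ everywhere. It has variation $O(P)$ and Lipschitz constant $O(R^{j+2})$. Since $F_b$ has bounded coefficients, Lemma~\ref{lem:zyg} shows that the second term is $O(P^{3/2}R^{-1/2})$.

\emph{The third term.} Let $s=\pm1$ be the sign of $F$ on each component of $\T\setminus\cZ$, and put $g=s(1-\beta)\chi$. The third term has modulus at most $2\int|F|(1-\beta)\chi=2\langle F,g\rangle$. As $1-\beta$ vanishes on $\cZ$, the function $g$ has variation $O(d)$ and Lipschitz constant $O(R^{j+2})$.

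By our supposition, $B$ misses $[R^{j-3},R^{j+4})$. So $[R^{j-2},R^{j+3}]$ lies in one stretch. Let $\lambda$ be its pattern and $\alpha_0$ the mean of $\lambda$. As $F$ is even, $a_t=\lambda(|t|)$ for $R^{j-2}\le|t|\le R^{j+3}$. Since $\sum_t\hat g(t)=g(0)=0$, we have
\[ \langle F,g\rangle=\sum_t(a_t-\alpha_0)\overline{\hat g(t)}=\Big\langle\sum_{|t|\le R^{j+3}}(\lambda(|t|)-\alpha_0)e(tx),\ g\Big\rangle+O\big(R^{-1}+\sqrt{d/R}\big). \]
Here we used $|\hat g(t)|\ll R^{1-j}$ for $|t|<R^{j-2}$, and Lemma~\ref{lem:zyg} for $|t|>R^{j+3}$. By \eqref{eq:partial}, the last sum has modulus at most $2P$ on the support of $g$. So the third term is $O(PR^{1-j}+\sqrt{d/R})$.

Altogether, $|c_0|\ll P^{18}R^{-1/4}\le P^{-7}\eps$. This contradicts \eqref{eq:jump}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:structure}}\label{sec:proofs}

Let $f\ne0$ be a cosine polynomial with coefficients in $S$ and at most $d$ sign changes. Increasing $d$ to a constant if necessary, we may assume that it is large in terms of $S$. Put $F(x)=2f(2\pi x)$, so that $a_0=2C_0$ and $a_t=C_{|t|}$ for $t\ne0$. After replacing $S$ by $S\cup\{2s:s\in S\}\cup\{0\}$, we are in the setting of Sections~\ref{sec:reduction} and~\ref{sec:structured}, with $P=d^{O(1)}$.

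We first choose $\eps$. A non-zero pattern cannot vanish at $|U|$ consecutive integers. So if $S$ has no negative element, we may take $\eps=Q^{-2}$. In general, a non-zero mean has modulus at least the reciprocal of the period, and we use Lemma~\ref{lem:period}. This gives
\begin{equation}\label{eq:R}
\log R\ll\begin{cases}\log d&\text{if $S$ has no negative element,}\\ \sqrt d\,(\log d)^2\log\log d&\text{in general.}\end{cases}
\end{equation}
Let $H=C\sqrt d\log d\log\log d$ and $J=\lceil CH\log H\rceil$, where $C=C(S)$ is a large constant. Then $\|G\|_1\le H$. For large $d$ we also have $11H\le P$ and $J\log R\le d^2\le P$. So Theorem~\ref{thm:scales} applies to $G$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
There are at most $|B|+1$ stretches, and at most $(2W+1)|B|$ integers lie outside them. Treat each of these integers, and also $0$, as an interval by itself. By Theorem~\ref{thm:scales}(1), the number of intervals is at most $\exp(O(H\log d))\le\exp(O(\sqrt d\log^3d))$. Lemma~\ref{lem:period} gives the same bound for the periods.
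\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
By parts (2) and (3) of Theorem~\ref{thm:scales} and the choice of $J$, there is a $j\in[4,J-3]$ such that $j$ and $j+1$ are sparse and none of $j-3,\dots,j+3$ is occupied. By Lemma~\ref{lem:structured}, every stretch with at least $R^j$ elements carries a pattern of mean zero. By \eqref{eq:partial}, the sum of the $a_t$ over any stretch is then $O(R^J)$. Hence
\[ 2|f(0)|=\Big|\sum_ta_t\Big|\ll(|B|+1)(W+R^J)\ll P^{200H}R^J. \]
With $N=|f(0)|$, this gives $\log N\ll H\log H\log R$. By \eqref{eq:R},
\[ \log N\ll\begin{cases}\sqrt d\,(\log d)^3\log\log d&\text{if $S$ has no negative element,}\\ d\,(\log d)^4(\log\log d)^2&\text{in general.}\end{cases} \]
For large $N$ this forces the number of sign changes to be large, so we may take $d$ to be exactly that number. In the two cases we obtain, respectively,
\[ d\gg\frac{(\log N)^2}{(\log\log N)^6(\log\log\log N)^2}\qquad\text{and}\qquad d\gg\frac{\log N}{(\log\log N)^4(\log\log\log N)^2}. \]
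For large $N$ these exceed the bounds in Theorem~\ref{thm:general}. Theorem~\ref{thm:main} is the case $S=\{0,1\}$, since $f_A(0)=|A|$.
\end{proof}

\end{document}
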